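\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\s}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\sh}{\mathsf{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\allowdisplaybreaks

\title{The temporal persistence exponent of\\ stationary KPZ growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A theorem of Molchan says that fractional Brownian motion of index $H$ stays below a fixed level up to time $t$ with probability $t^{-(1-H)+o(1)}$. The centred height above one site of a stationary Kardar--Parisi--Zhang (KPZ) interface is not Gaussian, but it has stationary increments of order $t^{1/3}$. It has been conjectured since the late 1990s that its persistence exponent is accordingly $2/3$. We prove this, for both signs, for the KPZ equation, the KPZ fixed point and the asymmetric simple exclusion process at density $1/2$. More precisely, the probability of staying below $y$, or above $-y$, up to time $t$ is comparable to $y^2t^{-2/3}$. For the KPZ fixed point it is asymptotic to a constant multiple of this quantity, and the record times have Hausdorff dimension $1/3$. We regard the interface as a Markov additive process whose modulator is the whole profile, and adapt the combination of path splitting and time reversal that Kyprianou, Motala and Rivero used for Williams' decomposition.

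\medskip
\noindent{\bf Key words:} Persistence, KPZ equation, KPZ fixed point, exclusion process, Markov additive processes, duality.\\
\noindent{\bf Mathematics Subject Classification:} 60K35, 60G18, 60H15, 60J25.
\end{abstract}

\section{Introduction}

This article concerns the time for which a growing interface, observed above one site, stays ahead of or behind its mean.

Molchan \cite{Molchan} proved that the persistence exponent of fractional Brownian motion is $1-H$. Krug et al.\ \cite{Krug} had arrived at the same value in the study of linear interface models, where it reads $\theta_S=1-\beta$. Here $\beta$ is the growth exponent, and $t^{-\theta_S}$ is the probability that, in the steady state, the height fluctuation does not return to its initial value before time $t$. In the one-dimensional KPZ class $\beta=1/3$, which leads to the conjecture
\begin{equation}\label{conj}
\theta_S^+=\theta_S^-=2/3 .
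\end{equation}
The two signs refer to the two sides of the initial value. The conjecture is supported by the simulations of Kallabis and Krug \cite{KK} and by experiments on combustion fronts \cite{Merikoski}; see the survey \cite{BMS}. KPZ growth has no up--down symmetry, and in other nonlinear models the two exponents are numerically different \cite{Constantin}. We know of no earlier proof of \eqref{conj}. Persistence in the spatial direction, studied for instance in \cite{FF}, is a different question.

The closest rigorous work is that of Aurzada, Guillotin-Plantard and P\`ene \cite{AGP} and of Lyu and Sivakoff \cite{LS}. They relate persistence for sequences with stationary increments to the growth of the expected maximum. Outside the skip-free case this gives upper and lower bounds at different levels, in general with a loss. The levels can be compared when the increments are positively associated or the process is Gaussian, and neither is the case here. For rough fractional Brownian motion, sharp asymptotics were obtained recently by M\"onch \cite{Monch}.

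Our starting point is the proof by Kyprianou, Motala and Rivero \cite{KMR} of Williams' path decomposition for self-similar Markov processes. They split a Markov additive process (MAP) according to the position of its extremum. The two pieces are independent given the modulator, and the first is read backwards as a path of the dual MAP. In this way they extend the duality identity of Silverstein \cite{Silverstein}. A growing interface is also a MAP: the ordinate is the height at the origin and the modulator is the profile seen from there. In equilibrium it is its own dual, after being turned upside down.

The theorems of \cite{KMR} do not apply to this MAP. They require a transient ordinate and ladder times of finite mean, and they rely on the Markov renewal theorem. We replace that theorem by two arguments. The first resamples the profile in a window, and shows that conditioning on persistence does not make it atypical. This gives bounds that are sharp up to constants. The second uses coalescence to make two reflected interfaces agree over a macroscopic time. This gives exact asymptotics.

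We first describe the class of processes for which the bounds hold.

\section{Main assumptions}

\subsection{Interfaces as Markov additive processes}

A \emph{profile} is a continuous function $\theta:\R\to\R$ with $\theta(0)=0$. We work in one of two settings.
\begin{itemize}
\item In the \emph{continuous setting}, $\s$ is the separable Banach space of profiles with $\theta(x)=o(|x|)$ at infinity, with norm $\sup_x|\theta(x)|/(1+|x|)$. The measure $\pi$ is the law of two-sided Brownian motion with variance $\sigma^2$.
\item In the \emph{lattice setting}, $\s$ consists of the profiles with slope $\pm1$ on each $[j,j+1]$, $j\in\Z$. Under $\pi$ these slopes are independent and symmetric, and $\sigma=1$.
\end{itemize}
Let $(\xi,\Theta)$ be a MAP on $\R\times\s$, with law $\bP_\theta$ when started from $(0,\theta)$. This means that, given the past up to time $t$, the process $(\xi_{t+s}-\xi_t,\Theta_{t+s})_{s\ge0}$ has law $\bP_{\Theta_t}$. We take $\xi$ to be c\`adl\`ag and write $\bP=\int\pi(\dd\theta)\bP_\theta$. The interface is $h_t=\xi_t+\Theta_t$, so that $\xi_t=h_t(0)$.

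\subsection{Duality and comparison}

\begin{assumption}\label{A1}
For each $t>0$, the triples $(\Theta_0,\xi_t,\Theta_t)$ and $(-\Theta_t,\xi_t,-\Theta_0)$ have the same law under $\bP$.
\end{assumption}

This is a special case of the weak reversibility assumed in \cite{KMR}. It implies that $\pi$ is invariant for $\Theta$ and that $\xi$ has stationary increments under $\bP$. Applying it successively to the intervals of a partition of $[0,m]$, we see that under $\bP$
\begin{equation}\label{reverse}
(\xi_m-\xi_{m-s},-\Theta_{m-s})_{0\le s\le m}\quad\text{and}\quad(\xi_s,\Theta_s)_{0\le s\le m}
\end{equation}
have the same finite-dimensional distributions.

\begin{assumption}\label{A2}
If $\theta,\theta'\in\s$ and $\theta\le\theta'+a$ for a constant $a\ge0$, then the ordinates under $\bP_\theta$ and $\bP_{\theta'}$ can be coupled so that $\xi_t\le\xi'_t+a$ for all $t$.
\end{assumption}

\subsection{Size of the fluctuations}

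Fix $\beta\in(0,1)$ and put $\gamma=1/\beta-1$.

\begin{assumption}\label{A3}
For every $k\ge1$ we have $\bE\sup_{s\le1}|\xi_s|^k<\infty$, and $\bE|\xi_t|^k\le C_kt^{\beta k}$ for $t\ge1$.
\end{assumption}

Then $\bE\xi_t=0$, because $n\bE\xi_t=\bE\xi_{nt}=o(n)$. For $k>1/\beta$, dyadic chaining bounds the $L^k$ norm of $\sup_{s\le2^n}|\xi_s|$ by $C\sum_{j=0}^n2^{(n-j)/k}2^{j\beta}$. Hence, for every $k$,
\begin{equation}\label{supmom}
\bE\sup_{s\le t}|\xi_s|^k\le C_kt^{\beta k},\qquad t\ge1 .
\end{equation}

The last assumption says that a typical profile does not determine the sign of the fluctuation. Let
\[
\s_{K,\ell}=\{\theta\in\s:\ |\theta(x)|\le K\ell+|x|/\ell\ \text{ for all }x\}.
\]

\begin{assumption}\label{A4}
For each $K\ge1$ there are $c_K>0$ and $\ell_K\ge1$ such that, for $\ell\ge\ell_K$, $m=\ell^{1/\beta}$ and $\theta\in\s_{K,\ell}$,
\[
\bP_\theta(\xi_m>2\ell)\ge c_K\qquad\text{and}\qquad\bP_\theta(\xi_m<-2\ell)\ge c_K .
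\]
\end{assumption}

\subsection{Three growth models}\label{models}

\emph{The KPZ equation.} Let $Z$ solve $\partial_tZ=\frac12\partial_x^2Z+Z\dot W$ with $Z_0=\e^\theta$, where $\dot W$ is space--time white noise. Then $h_t=\log Z_t+t/24$ is the Cole--Hopf solution of the KPZ equation with its mean velocity removed. We are in the continuous setting with $\sigma^2=1$. See \cite{BG,AJRS} for the construction.

\smallskip
\emph{The KPZ fixed point.} Let $\cL$ be the directed landscape \cite{DOV}. The KPZ fixed point \cite{MQR,NQR} is
\begin{equation}\label{var}
h_t(x)=\sup_{z\in\R}\{\theta(z)+\cL(z,0;x,t)\}.
\end{equation}
We are in the continuous setting with $\sigma^2=2$. The dynamics and $\pi$ are invariant under the scaling $h\mapsto\ell^{-1}h_{\ell^3t}(\ell^2x)$.

\smallskip
\emph{The asymmetric simple exclusion process (ASEP).} In the lattice setting, fix $q\ge0$. Let each local maximum of a height function $H_t$ drop by $2$ at rate $1+q$, and each local minimum rise by $2$ at rate $q$. Put $h_t=H_t+t/2$. The slopes form an exclusion process at density $1/2$, and $-\xi_t/2$ is the centred current across a bond.

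\section{Main results}

We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants on the stated range. The first result is the relation $\theta_S=1-\beta$.

\begin{theorem}\label{T1}
Suppose that Assumptions \ref{A1}--\ref{A4} hold, and fix $\delta_0\in(0,1]$. The following statements hold for either sign.
\begin{enumerate}
\item[(i)] For $\delta\ge\delta_0$ and $n\ge1$,
\[
\bP(\pm\xi_{k\delta}<0\text{ for }k=1,\dots,n)\asymp n^{-(1-\beta)} .
\]
\item[(ii)] For $\delta_0\le m\le t$,
\[
\bP\Big(\sup_{[0,m]}\pm\xi>\sup_{[m,m+t]}\pm\xi\Big)\asymp(m/t)^{1-\beta}.
\]
\item[(iii)] Let $y_0>0$ satisfy $\bP(\sup_{s\le m}|\xi_s|>y_0)=O(m^2)$ as $m\downarrow0$. For $t\ge1$ and $y_0\le y\le t^\beta$,
\[
\bP\Big(\sup_{s\le t}\pm\xi_s\le y\Big)\asymp y^{\gamma}\,t^{-(1-\beta)} .
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[The KPZ persistence exponent]\label{T2}
The three models of Section \ref{models} satisfy Assumptions \ref{A1}--\ref{A4} with $\beta=1/3$. In particular, for each of them and each $\delta>0$,
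\[
\bP\big(\pm h_{k\delta}(0)<0\text{ for }k=1,\dots,n\big)\asymp n^{-2/3},
\qquad
\bP\Big(\sup_{s\le t}\pm h_s(0)\le y\Big)\asymp\frac{y^2}{t^{2/3}},
\]
for $n,t\ge1$ and $y_0\le y\le t^{1/3}$. Here $y_0=3$ for ASEP, and $y_0>0$ is arbitrary for the other two models.
\end{theorem}

The first estimate is the form in which \eqref{conj} is tested numerically. For the universal limit we can say more.

\begin{theorem}\label{T3}
For the stationary KPZ fixed point there are $\kappa_+,\kappa_-\in(0,\infty)$ such that, for all $y>0$,
\[
\lim_{t\to\infty}t^{2/3}\,\bP\Big(\sup_{s\le t}\pm h_s(0)\le y\Big)=\kappa_\pm\,y^2 .
\]
\end{theorem}

We do not prove the existence of this limit for the KPZ equation or for ASEP. Nor do we treat the transient exponents of \cite{KK}, for which observation starts from a flat interface.

Section \ref{S4} contains the duality identity and the proof of Theorem \ref{T1}. Section \ref{S5} verifies the assumptions for the three models, and Section \ref{S6} proves Theorem \ref{T3}. In Section \ref{S7} we find the dimension of the record times of the KPZ fixed point for general initial data.

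\section{Calculations for MAPs}\label{S4}

The assumptions are preserved when $(\xi,\Theta)$ is replaced by $(-\xi,-\Theta)$, so we treat only the sign $+$. Let the time set $\T$ be either $\delta\Z_+$ with $\delta\ge\delta_0$, or $[0,\infty)$, in which case we put $\delta=0$. In this section all times lie in $\T$. Constants may depend on $\delta_0$ but not on $\delta$. Define
\[
M_t=\sup_{s\le t}\xi_s,\qquad I_t=-\inf_{s\le t}\xi_s,\qquad\mu(t)=\bE M_t,\qquad p_t(y)=\bP(M_t\le y).
\]

\subsection{Splitting and duality}

For a given $m>0$, put
\[
D_m=M_m-\xi_m,\qquad M'_t=\sup_{s\le t}(\xi_{m+s}-\xi_m).
\]
The supremum over $[0,m]$ exceeds that over $[m,m+t]$ exactly when $M'_t<D_m$. The second identity below is a version of the record identities of \cite{AGP,LS}. The first expresses its right-hand side through the dual process.

\begin{lemma}\label{dual}
For $x\in\R$ and $y\ge0$,
\begin{equation}\label{split}
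\bP(D_m>x,\,M'_t\le y)=\int_\s\pi(\dd\theta)\,\bP_{-\theta}(I_m>x)\,\bP_\theta(M_t\le y)\le\bP(I_m>x)\,p_t(y).
\end{equation}
Moreover $\mu$ is concave on $\T$, and
\begin{equation}\label{flux}
\mu(m+t)-\mu(t)=\int_0^\infty\bP(M'_t\le y<D_m)\,\dd y .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{reverse}, $(D_m,\Theta_m)$ has the law of $(I_m,-\Theta_0)$. The Markov additive property at time $m$ and the symmetry of $\pi$ give the equality in \eqref{split}.

By Assumption \ref{A2}, $\bP_{-\theta}(I_m>x)$ is increasing in $\theta$ for the pointwise order, and $\bP_\theta(M_t\le y)$ is decreasing. Condition on the values of $\theta$ on a finite grid containing $0$. The conditional expectations of these two functions are monotone, in opposite directions, in the independent increments of $\theta$ taken outwards from $0$. Harris' inequality applies to them. Letting the grid increase and using martingale convergence gives the inequality in \eqref{split}.

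Next, $M_{m+t}=\xi_m+M'_t+(D_m-M'_t)^+$. Taking expectations gives \eqref{flux}. Its right-hand side is nonincreasing in $t$ for every $m$. Thus the monotone function $\mu$ is midpoint concave, and hence concave.
\end{proof}

\subsection{The modulator on the persistence event}

To bound $p_t$ from above we need to reverse the inequality in \eqref{split}, up to a constant. The danger is that persistence comes only from profiles for which the dual factor is tiny. The next lemma excludes this at any level above which $p_t$ grows at most polynomially. Write $\|\theta\|_R=\max_{[-R,R]}|\theta|$, and recall that $\int\|\theta\|_R^k\,\pi(\dd\theta)\le C_kR^{k/2}$ for $R\ge1$.

\begin{lemma}\label{resample}
There are constants $a$ and $C_0$, depending only on $\sigma$ and $\beta$, with the following properties. If $R\ge1$ is an integer and $B\subset\s$ is an event determined by the profile on $[-R,R]$, then
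\begin{equation}\label{window}
\bP(M_t\le y,\ \Theta_0\in B)\le2\int_Bp_t\big(y+\|\theta\|_R+a\sqrt R\big)\,\pi(\dd\theta).
\end{equation}
If $\ell\ge1$ and $p_t(\lambda\ell)\le b\lambda^\gamma$ for all $\lambda\ge1$, then for all $A,K\ge1$,
\begin{equation}\label{typical}
\bP(M_t\le A\ell,\ \Theta_0\notin\s_{K,\ell})\le C_0\,bA^\gamma/K .
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta$ and $\tilde\theta$ be independent with law $\pi$. Let $\theta'$ have the increments of $\tilde\theta$ on $[-R,R]$ and those of $\theta$ elsewhere. Then $\theta'$ has law $\pi$, is independent of the restriction of $\theta$ to $[-R,R]$, and satisfies $\theta'\le\theta+\|\theta\|_R+\|\tilde\theta\|_R$.

Choose $a$ so that the event $\{\|\tilde\theta\|_R\le a\sqrt R\}$ has probability at least $1/2$ for all $R$. This event is independent of $\theta$, and on it Assumption \ref{A2} gives
\[
\bP_\theta(M_t\le y)\le\bP_{\theta'}\big(M_t\le y+\|\theta\|_R+a\sqrt R\big).
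\]
Integrating over $\{\theta\in B\}$ proves \eqref{window}.

For $j\ge1$ put $R_j=\lceil j\ell^2\rceil$ and $N_j=\|\theta\|_{R_j}/\ell$. If $\theta\notin\s_{K,\ell}$, then $\theta$ belongs to $B_j=\{N_j>K+j-1\}$ for some $j$. The moment of order $2\gamma+4$ gives
\begin{equation}\label{Bj}
\int_{B_j}N_j^\gamma\,\dd\pi\le\frac{Cj^{\gamma+2}}{(K+j-1)^{\gamma+4}}\le\frac C{(K+j-1)^2}.
\end{equation}
On $B_j$ we have $N_j\ge j$, so that $A\ell+\|\theta\|_{R_j}+a\sqrt{R_j}\le CAN_j\ell$. Apply \eqref{window} to each $B_j$ and sum over $j$ to obtain \eqref{typical}.
\end{proof}

\begin{proposition}\label{upper}
For $t\ge\delta_0$ and $y\ge0$ we have $p_t(y)\le C(1+\delta^\beta+y)^\gamma\,t^{\beta-1}$.
\end{proposition}

\begin{proof}
Fix $K=\max(1,2^{\gamma+2}C_0)$, and let
\[
\Lambda=\{\ell\ge\ell_K:\ \ell^{1/\beta}\in\T\},\qquad b_*=\sup_{\ell\in\Lambda}\ell^{-\gamma}p_t(\ell)\in(0,1].
\]
Choose $\ell\in\Lambda$ with $p_t(\ell)\ge b_*\ell^\gamma/2$, and put $m=\ell^{1/\beta}=\ell^{\gamma+1}$. For $\lambda\ge1$ the interval $[\lambda\ell,2\lambda\ell]$ meets $\Lambda$. Hence
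\[
p_t(\lambda\ell)\le b_*(2\lambda\ell)^\gamma\le2^{\gamma+1}p_t(\ell)\,\lambda^\gamma .
\]
By \eqref{typical} and the choice of $K$,
\[
\bP(M_t\le\ell,\ \Theta_0\in\s_{K,\ell})\ge p_t(\ell)/2 .
\]
For $\theta\in\s_{K,\ell}$, Assumption \ref{A4} gives $\bP_{-\theta}(I_m>2\ell)\ge c_K$. Restrict the integral in \eqref{flux} to $[\ell,2\ell]$ and use the equality in \eqref{split}. We get
\[
\mu(m+t)-\mu(t)\ge c_K\,\ell\,p_t(\ell)/2\ge c_K\,b_*\,m/4 .
\]
By concavity and \eqref{supmom}, the left-hand side is at most $m\mu(t)/t\le Cmt^{\beta-1}$. Thus $b_*\le Ct^{\beta-1}$. Finally, for every $y\ge0$ the interval $[y,\,y+\ell_K+\delta^\beta]$ meets $\Lambda$, and $p_t$ is nondecreasing.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

By \eqref{Bj}, there is $K$ such that $\pi(\s_{K,\ell})\ge1/2$ for all $\ell\ge1$. Assumption \ref{A4} then gives $\mu(t)\ge ct^\beta$ for large $t$. In view of \eqref{supmom}, we can fix an integer $N\ge2$ such that $\mu(Nt)-\mu(t)\ge t^\beta$ for all $t\ge\delta_0$. By concavity,
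\begin{equation}\label{slope}
\mu(m+t)-\mu(t)\ge\frac{m\,t^{\beta-1}}{N},\qquad0<m\le t,\quad t\ge\delta_0 .
\end{equation}

Now let $\delta_0\le m\le t$ and $\ell=m^\beta$. Since $m\ge\delta$, Proposition \ref{upper} and \eqref{supmom} give, for $y\ge\ell$,
\[
p_t(y)\le Cy^\gamma t^{\beta-1},\qquad\bP(I_m>y)\le C(\ell/y)^{\gamma+2}.
\]
By \eqref{split} it follows that
\begin{equation}\label{arg1}
\bP(M'_t<D_m)\le\sum_{j\ge0}\bP(I_m>j\ell)\,p_t\big((j+1)\ell\big)\le C\ell^\gamma t^{\beta-1}=C(m/t)^{1-\beta}.
\end{equation}
The same bounds show that, for $A\ge1$, the range $y>A\ell$ contributes at most $CA^{-1}mt^{\beta-1}$ to \eqref{flux}. Fix $A$ so that this is at most half the right-hand side of \eqref{slope}. The range $y\le A\ell$ contributes at most $A\ell\,\bP(M'_t<D_m,\,M'_t\le A\ell)$. Therefore
\begin{equation}\label{arg2}
\bP(M'_t<D_m,\ M'_t\le A\ell)\ge c\,(m/t)^{1-\beta}.
\end{equation}

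For $\T=[0,\infty)$, the estimates \eqref{arg1} and \eqref{arg2} prove (ii). For $\T=\delta\Z_+$, $m=\delta$ and $t=n\delta$, the event $\{M'_t<D_m\}$ says that $\xi_{k\delta}<0$ for $k=1,\dots,n+1$. This proves (i), the case of a single sample following by monotonicity.

For (iii) take $\T=[0,\infty)$. The upper bound is Proposition \ref{upper}. For $A\le y\le t^\beta$, the lower bound is \eqref{arg2} with $\ell=y/A$. It remains to show that $p_t(y_0)\ge ct^{\beta-1}$. For $m\le1\le t$, Lemma \ref{dual}, Proposition \ref{upper} and \eqref{slope} give
\[
\frac{m\,t^{\beta-1}}N\le y_0\,p_t(y_0)+Ct^{\beta-1}\,\bE\big[(1+I_m)^{\gamma+1};\,I_m>y_0\big].
\]
By H\"older's inequality the expectation is $O(m^{3/2})$. A sufficiently small fixed $m$ gives the claim. \hfill$\square$

\section{Proof of Theorem \ref{T2}}\label{S5}

Assumption \ref{A2} holds in each model when the two interfaces are driven by the same noise. For the fixed point this is clear from \eqref{var}. For the KPZ equation it follows from linearity and the positivity of the Green's function. For ASEP, the two kinds of update at a site $x$ are
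\[
H(x)\leftarrow\max\{H(x-1),H(x+1)\}-1,\qquad H(x)\leftarrow\min\{H(x-1),H(x+1)\}+1,
\]
and both are monotone and commute with the addition of constants. We now state the known results needed for the other assumptions.

\subsection{Results from the literature}

The directed landscape is continuous, has independent increments in time, and is invariant in law under translations. By \cite[Corollary 10.7]{DOV}, for each $T$ there is a random $\Gamma$ such that
\begin{equation}\label{DOV}
\Big|\cL(z,0;x,s)+\frac{(z-x)^2}s\Big|\le\Gamma\,(1+|x|+|z|)^{1/2},\qquad\bP(\Gamma>u)\le C\e^{-cu^{3/2}},
\end{equation}
for all $x,z\in\R$, $0<s\le T$ and $u>0$.

ASEP converges to the fixed point in the following sense. Suppose that the rescaled initial profiles $\ell^{-1}\theta_\ell(2\ell^2x)$ are bounded in modulus by $C(1+|x|)$ and converge locally uniformly to $f$. Then, for each $t>0$,
\begin{equation}\label{conv}
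\ell^{-1}h_{2\ell^3t}(2\ell^2x)\ \Longrightarrow\ \sup_z\{f(z)+\cL(z,0;x,t)\}
\end{equation}
in the sense of finite-dimensional distributions in $x$. See \cite{MQR,NQR} for $q=0$ and \cite{QS,ACH} in general.

Let $\mathcal Z$ solve the stochastic heat equation started from a Dirac mass at $0$. Define
\[
\cA_\ell(z)=\ell^{-1}\Big(\log\mathcal Z_{\ell^3}(\ell^2z)+\frac{\ell^3}{24}\Big)+\frac{z^2}2,\qquad\cA(z)=\cL(z,0;0,1)+z^2 .
\]
The family $(\cA_\ell)_{\ell\ge1}$ has the following properties.
\begin{enumerate}
\item[(a)] Each $\cA_\ell$ is stationary, and $\cA_\ell(0)$ converges in law to a positive multiple of a GUE Tracy--Widom variable, whose support is $\R$ \cite{ACQ}.
\item[(b)] The family is tight for locally uniform convergence as $\ell\to\infty$ \cite{CH}.
\item[(c)] The variables $\sup_z(|\cA_\ell(z)|-z^2/4)$ are bounded in every $L^k$ \cite[Section 4]{CGH}.
\item[(d)] The finite-dimensional distributions of $\cA_\ell$ are associated. Indeed, $\mathcal Z$ is a weak limit of increasing functions of independent variables \cite{AKQ}, and association passes to weak limits.
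\end{enumerate}
The Airy$_2$ process $\cA$, viewed as a constant family, has the same properties. Here (c) follows from \eqref{DOV}, and (d) holds because $\cA$ is a limit of last passage times \cite{Johansson}.

\begin{lemma}\label{spread}
For every $b>0$, the probabilities of the events
\[
\{\cA_\ell(z)\le z^2/3-b\ \text{ for all }z\}\qquad\text{and}\qquad\{\cA_\ell\ge b\text{ on }[0,1]\}
\]
are bounded away from zero for large $\ell$. The same events for $\cA$ have positive probability.
\end{lemma}

\begin{proof}
By (a), the events $\{\cA_\ell(0)<-b-1\}$ and $\{\cA_\ell(0)>b+1\}$ have probability at least some $2c>0$ for large $\ell$. By (b), there is $\eta>0$ such that the oscillation on $[0,\eta]$ exceeds $1$ with probability at most $c$. Hence, for each interval $J$ of length $\eta$, both $\{\cA_\ell\le-b\text{ on }J\}$ and $\{\cA_\ell\ge b\text{ on }J\}$ have probability at least $c$. By (c), there is $R$ such that $\cA_\ell(z)\le z^2/3-b$ for all $|z|\ge R$ with probability at least $1/2$.

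Cover $[-R,R]$ and $[0,1]$ by finitely many intervals $J$ and apply (d). This is allowed because each event is a decreasing limit of monotone events involving finitely many coordinates.
\end{proof}

\subsection{Duality}

The time reversal of stationary ASEP is ASEP with the two rates exchanged. Changing the sign of the height function exchanges maxima and minima, and so exchanges the rates again. Thus $(H_t(0)-H_{t-s})_{s\le t}$ has the finite-dimensional distributions of $(H_s)_{s\le t}$. This gives Assumption \ref{A1} for ASEP.

That assumption is preserved by rescaling, by adding a constant drift to $\xi$, and by limits in finite-dimensional distributions. The stationary KPZ equation is such a limit of stationary weakly asymmetric exclusion processes \cite{BG}. The stationary fixed point is such a limit of stationary ASEP. To see this, realise the convergence of the rescaled initial random walks almost surely in the weighted norm, and apply \eqref{conv} conditionally on them.

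\subsection{Fluctuations}

\emph{The KPZ fixed point.} Under $\bP_\theta$, the variable $\xi_{\ell^3}/\ell$ has the law of
\[
\sup_z\{\ell^{-1}\theta(\ell^2z)+\cA(z)-z^2\}.
\]
For $\theta\in\s_{K,\ell}$, this is at most $K+1-b$ on the first event of Lemma \ref{spread} and at least $b$ on the second. Assumption \ref{A4} follows. The same argument shows that
\begin{equation}\label{support}
\begin{gathered}
\text{for $t>0$ and continuous initial data of at most linear growth,}\\
\text{the law of $h_t(0)$ is unbounded in both directions.}
\end{gathered}
\end{equation}
Under $\bP$, the variable $\xi_t$ has the law of $t^{1/3}\xi_1$, and $\xi_1$ has all moments by (c). Kolmogorov's criterion gives $\bE\sup_{s\le m}|\xi_s|^k\le C_km^{k/3}$ for all $m$. So Assumption \ref{A3} holds and every $y_0>0$ is admissible.

\smallskip
\emph{The KPZ equation.} By linearity and reversal of the noise, under $\bP_\theta$ the variable $\exp(\xi_{\ell^3})$ has the law of
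\begin{equation}\label{convol}
\ell^2\int_\R\exp\Big(\ell\big[\ell^{-1}\theta(\ell^2z)+\cA_\ell(z)-z^2/2\big]\Big)\dd z .
\end{equation}
Let $\ell\ge1$ and $\theta\in\s_{K,\ell}$. On the first event of Lemma \ref{spread} this quantity is at most $\e^{\ell(K+C-b)}$, with $C$ absolute. On the second it is at least $\e^{\ell(b-K-2)}$. This gives Assumption \ref{A4}.

Under $\bP$, the function $\ell^{-1}\theta(\ell^2z)$ is a standard Brownian motion. By (c), the bracket in \eqref{convol} is at most $Y-z^2/8$ on $\R$ and at least $-Y$ on $[0,1]$, where $Y$ is bounded in every $L^k$ uniformly in $\ell$. Hence $\bE|\xi_t|^k\le C_kt^{k/3}$ for $t\ge1$.

For $s\le1$ we use standard short-time bounds; see \cite{AJRS,HL}. The ratio of $\mathcal Z_s(x)$ to the heat kernel has bounded moments of every positive and negative order, and differs from $1$ by $O(s^{1/4})$ in every $L^k$, uniformly in $x$. The inequalities of Minkowski and Jensen give $\bE|Z_s(0)-1|^k\le C_ks^{k/4}$ and $\bE Z_s(0)^{-k}\le C_k$. Since $|\log u|\le|u-1|(1+1/u)$, we obtain $\bE|\xi_s|^k\le C_ks^{k/4}$. Kolmogorov's criterion completes the verification of Assumption \ref{A3} and shows that every $y_0>0$ is admissible.

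\smallskip
\emph{ASEP.} Choose $\theta_\ell^\pm\in\s$ within distance $2$ of $\pm|x|/\ell$. Every $\theta\in\s_{K,\ell}$ satisfies
\[
\theta_\ell^--K\ell-2\le\theta\le\theta_\ell^++K\ell+2 .
\]
Assumption \ref{A4} follows from Assumption \ref{A2}, from \eqref{conv} with $t=1/2$ and $f(x)=\pm2|x|$, and from \eqref{support}.

The current estimates of Landon and Sosoe \cite{LaSo} imply that $\bP(|\xi_t|>ut^{1/3})\le C\e^{-cu}$ for $t\ge1$ and $0\le u\le ct^{2/3}$. Also $\sup_{s\le t}|\xi_s|\le t/2+2J_t$, where $J_t$, the number of attempted updates at the origin, is Poisson with mean $(1+2q)t$. Together with the Cauchy--Schwarz inequality on $\{|\xi_t|>ct\}$, these bounds give Assumption \ref{A3}. Since $\bP(J_m\ge2)=O(m^2)$, we may take $y_0=3$. \hfill$\square$

\section{Proof of Theorem \ref{T3}}\label{S6}

In this section $\T=[0,\infty)$, and $(\xi,\Theta)$ is either the MAP of the KPZ fixed point or its negative. By scaling and Theorem \ref{T2},
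\begin{equation}\label{allscales}
\mu(t)=\mu(1)\,t^{1/3},\qquad p_t(y)\le Cy^2t^{-2/3},\qquad y,t>0 .
\end{equation}
We use two consequences of \eqref{DOV}. Let $|\theta(x)|\le K(1+|x|)$ and $t\le T$. Then the supremum in \eqref{var} can be restricted to $|z|\le K'(1+|x|)$, and $|h_t(x)|\le K'(1+|x|)$. Here $K'$ depends only on $K$, $T$ and $\Gamma$, and has all moments. In particular, for a fixed landscape, $\theta\mapsto(\xi_t,\Theta_t)$ is continuous, uniformly in $t\le T$.

\subsection{Invariant measures of the reflected process}

For a starting point $v=(y,\theta)\in[0,\infty)\times\s$, put
\[
L_t=(I_t-y)^+,\qquad U_t=y+\xi_t+L_t,\qquad X_t=(U_t,\Theta_t).
\]
Then $X$ is a Markov process and $L$ is an additive functional. Write $\bP_v$ for their law. Under $\bP$ we take $y=0$. By \eqref{reverse}, $X_t$ then has the law of $(M_t,-\Theta_0)$, and so $\bE L_t=\bE U_t=\mu(t)$. Define
\[
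V_T=\frac1{\mu(T)}\int_0^T\bP(X_t\in\cdot)\,\dd t .
\]
This is the occupation measure per unit of local time. Its limit points play the part of the excursion occupation measure in Silverstein's identity. Convergence will mean convergence of the integrals of bounded continuous functions that vanish for large $y$. For a measure $V$ we write $\bV=\int V(\dd v)\bP_v$.

\begin{lemma}\label{limits}
Every sequence $T_n\to\infty$ has a subsequence along which $V_T$ converges. Every limit $V$ is invariant for the time-one transition of $X$ and satisfies $\bV(L_1)=1$. Moreover, for $x\in\R$, $y,m>0$ and $A,K,\ell\ge1$,
\begin{align}
\bV(U_0<y,\ I_m>x)&\le Cy^2\,\bP(I_m>x),\label{V1}\\
\bV(U_0<A\ell,\ \Theta_0\notin\s_{K,\ell})&\le CA^2\ell^2/K.\label{V2}
\end{align}
\end{lemma}

\begin{proof}
Restrict $V_T$ to $\{y\le A\}$. By \eqref{window} and \eqref{allscales}, the marginal of the profile on $[-R,R]$ has density at most $C(A+\|\theta\|_R+a\sqrt R)^2$ with respect to $\pi$. This gives tightness on each window. It also shows that the mass of $\{\|\theta\|_R>R^{2/3}\}$ is $O(R^{-2})$, uniformly in $T$. Summing over large integers $R$ gives tightness in $\s$. A diagonal argument produces the subsequence.

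The bounds \eqref{V1} and \eqref{V2} hold for $V_T$ by \eqref{split}, \eqref{typical} and \eqref{allscales}. They pass to the limit because, for a fixed landscape, the events are open in $v$.

Let $\psi$ be bounded and continuous and vanish for $y>A$. Since $U_1\ge U_0-I_1$, both $\psi(X_1)$ and $L_1$ are bounded by a multiple of $(1+I_1)\mathbf 1_{\{U_0\le I_1+A\}}$. By \eqref{V1}, the integral of this bound over $\{I_1>n\}$ is at most
\[
C_A\sum_{j\ge n}(j+2)^3\,\bP(I_1>j),
\]
which tends to $0$ uniformly in $T$. We may therefore truncate continuously in $I_1$ and pass to the limit in
\[
\bV_T(\psi(X_1))-V_T(\psi)=O\Big(\frac1{\mu(T)}\Big),\qquad
\bV_T(L_1)=\frac1{\mu(T)}\int_0^T\big(\mu(t+1)-\mu(t)\big)\dd t .
\]
The right-hand sides tend to $0$ and $1$ respectively.
\end{proof}

Fix a continuous function $\varphi\ge0$ with compact support in $[0,\infty)$. We write $V(\varphi)=\bV(\varphi(U_0))$ and
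\[
\Phi_t=\sum_{k\in\Z,\ 0\le k<t}\varphi(U_k).
\]
The next lemma is a form of the ratio ergodic theorem. Its proof is the classical approximation by coboundaries; see \cite{Aaronson} for the background.

\begin{lemma}\label{LLN}
For each limit $V$ there is a measurable function $\varrho\ge0$ such that $\varrho(X_1)=\varrho(X_0)$, $\bV$-a.e., and $V(\varphi)=\bV(\varrho(X_0)L_1)$. Moreover, for every $\varepsilon>0$, as $m=\ell^3\to\infty$ through the integers,
\begin{equation}\label{weak}
\bV\Big(\sup_{t\le2m}|\Phi_t-\varrho(X_0)L_t|>\varepsilon\ell\Big)=o(\ell^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $\sh$ be the shift of paths by one unit of time. It preserves $\bV$. By \eqref{V1},
\[
\bV(U_k\le A\text{ for some }k\le m)\le\bV(U_0\le I_m+A)\le C_A\,m^{2/3}.
\]
A wandering subset of $\{U_0\le A\}$ with positive measure would make the left-hand side grow linearly in $m$. Hence $\sh$ is conservative.

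For an invariant event $B$, the martingale $\bP_{X_k}(B)$ converges to $\mathbf 1_B$. By recurrence it also returns infinitely often to every neighbourhood of its initial value. So $B$ is determined by $X_0$, up to a null set. Since $\bE_vL_1>0$ for all $v$ by \eqref{support}, the finite measure $L_1\bV$ is equivalent to $\bV$ on the invariant $\sigma$-field. Let $\varrho(X_0)$ be the Radon--Nikodym derivative of $\varphi(U_0)\bV$ with respect to $L_1\bV$ on that $\sigma$-field. Then
\[
w=\varphi(U_0)-\varrho(X_0)L_1\in L^1(\bV)
\]
is annihilated by every bounded invariant function.

Suppose that $\psi\in L^\infty(\bV)$ annihilates $u-u\circ\sh$ for all $u\in L^1(\bV)$. Adding a constant, we may assume that $\psi\ge0$, and then $\psi\bV$ is an invariant measure. For a set $B$ of finite measure, the first return map $\sh_B$ preserves the restrictions of both $\bV$ and $\psi\bV$. Expanding the square gives $\int_B(\psi\circ\sh_B-\psi)^2\,\dd\bV=0$. Letting $B$ increase to the whole space shows that $\psi$ is invariant, so $\psi$ annihilates $w$.

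By the Hahn--Banach theorem we can therefore write $w=u-u\circ\sh+r$, with $u$ bounded and $\bV(|r|)$ as small as we please. The supremum in \eqref{weak} is at most
\[
2\|u\|_\infty+\|\varphi\|_\infty+\sum_{k<2m}|r|\circ\sh^k+\max_{k<2m}\,(\varrho(X_0)L_1)\circ\sh^k .
\]
For large $\ell$, the measure in \eqref{weak} is thus at most
\[
\frac{6m}{\varepsilon\ell}\,\bV(|r|)+2m\,\bV\big(\varrho(X_0)L_1>\varepsilon\ell/3\big).
\]
The second term is $o(m/\ell)$ because $\varrho(X_0)L_1$ is integrable. Since $m/\ell=\ell^2$, the lemma follows.
\end{proof}

\subsection{Synchronisation}

We need three further facts.

First, for $z<z'$ the function $x\mapsto\cL(z',0;x,1)-\cL(z,0;x,1)$ is nondecreasing. For fixed $z,z'$ it is almost surely locally constant outside a set of Hausdorff dimension $1/2$ \cite{BGH}.

Second, $\sup_z\cL(z,0;0,1)$ is a positive multiple of a GOE Tracy--Widom variable \cite{Johansson}.

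Third, the Tracy--Widom laws give mass at least $\e^{-Cu^3}$ to each of $(-\infty,-u)$ and $(u,\infty)$ for large $u$ \cite{RRV}.

\begin{lemma}\label{sync}
For each $K$ there is an event $E$ of positive probability for the landscape, on which there are times $0<\tau<\tau'\le2$ with the following property. The path $(U_t)_{\tau\le t\le\tau'}$ and the increment $L_{\tau'}-L_\tau$ are the same for all starting points in $[0,K]\times\s_{K,1}$, and $L_{\tau'}-L_\tau\ge1$.
\end{lemma}

\begin{proof}
By the first fact and Fubini's theorem, there is a deterministic $x_0$ such that, almost surely, for each integer $R$ the difference with $(z,z')=(-R,R)$ is constant near $x_0$. If a sum of nondecreasing functions is constant, then so is each of them. Hence all the differences with $-R\le z<z'\le R$ are constant on a common neighbourhood of $x_0$. As $R$ is arbitrary, translation invariance lets us take $x_0=0$.

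For $|x|\le1$ and $\theta\in\s_{K,1}$, the maximisers in \eqref{var} at time $1$ lie in a common bounded interval. So there are deterministic $\rho\in(0,1)$ and $K_1$, and an event $E_1$ of positive probability determined by the landscape on $[0,1]$, on which
\begin{itemize}
\item the restriction of $\Theta_1$ to $[-\rho,\rho]$ is the same for all $\theta\in\s_{K,1}$;
\item $|\Theta_1(x)|\le K_1(1+|x|)$ and $U_1\le K_1$ for all starting points in $[0,K]\times\s_{K,1}$.
\end{itemize}

Write $\cL'(z,s)=\cL(z,1;0,1+s)$, which is independent of $E_1$. For $\eta\in(0,1)$, let $E_2$ be the event that
\[
K_1(1+|z|)+\cL'(z,s)<\cL'(0,s)\qquad\text{for all }|z|\ge\rho,\ 0<s\le\eta .
\]
Apply \eqref{DOV} after time $1$. For small $\eta$, the event $E_2$ occurs as soon as $\Gamma\le c/\eta$, where $c$ depends on $\rho$. Thus $\bP(E_2^c)\le C\exp(-c'\eta^{-3/2})$. On $E_1\cap E_2$, only the profile on $[-\rho,\rho]$ at time $1$ affects the height increments at the origin during $[1,1+\eta]$. So $\zeta_s=\xi_{1+s}-\xi_1$, $s\le\eta$, is the same for all starting points.

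If $\xi_t=h_t(0)$, let $E_3=\{\sup_z\cL'(z,\eta)\le-3K_1-1\}$. If $\xi_t=-h_t(0)$, let $E_3=\{\cL'(0,\eta)\ge K_1+1\}$. By scaling and the other two facts, $\bP(E_3)\ge\exp(-C/\eta)$ for small $\eta$. We can therefore fix $\eta$ so that $E=E_1\cap E_2\cap E_3$ has positive probability.

On $E$ we have $\zeta_\eta\le-K_1-1$. Let $\tau-1$ be the first time at which $\zeta$ hits $-K_1$, and let $\tau'=1+\eta$. Since $U_1\le K_1$,
\[
U_{1+s}=\zeta_s-\inf_{[0,s]}\zeta\quad\text{for }\tau\le1+s\le\tau',\qquad L_{\tau'}-L_\tau=-\inf_{[0,\eta]}\zeta-K_1\ge1 .\qedhere
\]
\end{proof}

\subsection{Identification of the limit}

Let $V$ and $V'$ be two limits, with functions $\varrho$ and $\varrho'$ as in Lemma \ref{LLN}. We show that $V(\varphi)=V'(\varphi)$. For an integer $m=\ell^3$, put
\[
Q_m(\dd v)=m^{-1}\,\bE_v[L_m]\,V(\dd v),
\]
and define $Q'_m$ in the same way. Since $\bV$ and $\varrho(X_0)$ are invariant, $Q_m$ is a probability measure and the law of $\varrho$ under $Q_m$ does not depend on $m$. The mean of this law is $V(\varphi)$.

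Let $A$ be a positive integer and $G=[0,A\ell)\times\s_{K,\ell}$. We have $L_m\le I_m\mathbf 1_{\{U_0<I_m\}}$. Split according to whether $I_m>A\ell$, and use \eqref{V1}, \eqref{V2} and scaling. This gives
\[
Q_m(G^c)\le C\sum_{j\ge A}(j+1)^3\,\bP(I_1>j)+CA^3/K .
\]
Given $\varepsilon>0$, fix $A$ and then $K\ge A$ so that this is less than $\varepsilon$, for both measures and all $m$. Let $E$ be the event of Lemma \ref{sync} for this $K$, transported to scale $\ell$. Its probability does not depend on $\ell$.

Call $v\in G$ \emph{good} for $V$ if
\[
\bP_v\Big(\sup_{t\le2m}|\Phi_t-\varrho(v)L_t|>\varepsilon\ell\Big)<\bP(E)/2 .
\]
By \eqref{weak} and Markov's inequality, the points of $G$ that are not good have $V$-measure $o(\ell^2)$. On $G$ we have $\bE_vL_m\le C_K\ell$ by scaling, so the density of $Q_m$ with respect to $V$ is at most $C_K\ell^{-2}$. Hence the good points have $Q_m$-measure at least $1-2\varepsilon$ for large $m$. The same holds for $V'$.

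Let $v$ be good for $V$ and $v'$ good for $V'$, and drive both processes by one landscape. With positive probability $E$ occurs and both suprema are at most $\varepsilon\ell$. For such a landscape the increments $\Delta\Phi$ and $\Delta L$ over $[\tau,\tau']$ are common to the two processes, and
\[
|\Delta\Phi-\varrho(v)\Delta L|\le2\varepsilon\ell,\qquad|\Delta\Phi-\varrho'(v')\Delta L|\le2\varepsilon\ell,\qquad\Delta L\ge\ell .
\]
Therefore $|\varrho(v)-\varrho'(v')|\le4\varepsilon$. Since the laws of $\varrho$ and $\varrho'$ do not depend on $m$, we conclude that
\[
(Q_1\otimes Q_1')\big(|\varrho(v)-\varrho'(v')|>4\varepsilon\big)\le4\varepsilon .
\]
As $\varepsilon$ is arbitrary, $\varrho$ and $\varrho'$ are almost everywhere equal to the same constant. Thus $V(\varphi)=V'(\varphi)$.

It follows that the first marginal of $V_T$ converges vaguely as $T\to\infty$. If $y>0$ is not an atom of the limit, then $T^{-1/3}\int_0^Tp_t(y)\,\dd t$ converges. Since $p_t(y)$ is nonincreasing in $t$, the monotone density theorem shows that $t^{2/3}p_t(y)$ converges. The limit is positive by Theorem \ref{T2}. Finally $p_t(y)=p_1(yt^{-1/3})$, so the limit exists for every $y>0$ and is proportional to $y^2$. \hfill$\square$

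\section{Record times of the KPZ fixed point}\label{S7}

We finish with an application away from equilibrium. Let $h$ be given by \eqref{var} with an upper semicontinuous initial condition $f:\R\to[-\infty,\infty)$, not identically $-\infty$, such that $f(x)\le C(1+|x|)$. This includes flat and narrow wedge data.

\begin{corollary}
For $r,T>0$, the set $\{t\in[r,r+T]:h_t(0)=\max_{r\le s\le t}h_s(0)\}$ almost surely has Hausdorff dimension $1/3$. The same holds with the minimum in place of the maximum.
\end{corollary}

\begin{proof}
The two cases are identical, so we treat the maximum. Consider first the stationary process, for which we may take $r=0$ and $T=1$. By Kolmogorov's criterion, $\xi$ is H\"older continuous of every order $\alpha<1/3$. It maps the record set onto $[0,M_1]$, and $M_1>0$ almost surely by \eqref{allscales}. So the dimension is at least $1/3$.

For all large $n$, if $[k/n,(k+1)/n]$ contains a record time then $D_{k/n}\le n^{-\alpha}$. By \eqref{reverse} and \eqref{allscales} for $-\xi$, this event has probability at most $Cn^{-2\alpha}(k/n)^{-2/3}$. The expected number of $k<n$ for which it occurs is $O(n^{1-2\alpha})$. By Fatou's lemma the dimension is at most $1-2\alpha$. Now let $\alpha\uparrow1/3$.

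For general $f$, let $g=h_r-h_r(0)$. This profile is independent of the landscape after time $r$, which we shift to time $0$, and it is bounded above by a random multiple of $1+|x|$. Sarkar and Vir\'ag \cite{SV} proved that its law on each $[-R,R]$ is absolutely continuous with respect to that of Brownian motion with variance $2$. With $\Gamma$ as in \eqref{DOV}, put
\[
b(z)=z^2/T-2\Gamma(1+|z|)^{1/2},\qquad\xi^R_s=\max_{|z|\le R}\{g(z)+\cL(z,0;0,s)\},\quad0<s\le T,
\]
and $\xi^R_0=0$. If $g(z)<b(z)$ for all $|z|\ge R$, then $\xi^R$ coincides with the unrestricted supremum.

Suppose for a moment that $g$ is Brownian, and condition on the landscape and on $g$ restricted to $[-R,R]$. On the event $\{g(\pm R)<b(\pm R)\}$, there is a positive conditional probability that $g<b$ outside this interval. By the stationary case, the record set of $\xi^R$ therefore has dimension $1/3$ almost surely on that event. Absolute continuity transfers this statement to the actual profile $g$. Almost surely $g<b$ on $\{|z|\ge R\}$ for some integer $R$, and the proof is complete.
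\end{proof}

\end{document}
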